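# The mean square of the Riemann zeta function in almost all short intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the typical behaviour of $\int_t^{t+H}|\zeta(\frac12+is)|^2\,ds$, $t\in[T,2T]$, at every scale with $H\log T\to\infty$ and $H\le T$. For $H\to\infty$ we prove an asymptotic formula, which agrees with the mean value $H\log T$ exactly when $\log H/\sqrt{\log\log T}\to\infty$. For fixed $H$ the limit is the critical chaos of Saksman and Webb. For $H\to0$ the integral splits into a log-normal factor and an independent critical Gaussian multiplicative chaos, as predicted by Fyodorov and Keating. We prove analogues for Dirichlet $L$-functions. All results are unconditional.

## 1. Introduction

Let $\tau$ be uniform on $[T,2T]$ and put
$$\mathcal I(H)=\int_0^H|\zeta(\tfrac12+i\tau+ih)|^2\,dh .$$
Its mean is asymptotic to $H\log T$. Its typical size is more delicate, because the exponent $2$ is critical in the sense of multiplicative chaos.

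### Previous results

- For $H=(\log T)^\theta$ with $\theta>-1$, Arguin, Ouimet and Radziwiłł [AOR] found the typical size up to a factor $(\log T)^{o(1)}$.
- For $H=1$, Harper [H1] proved $\mathbb E\,\mathcal I(1)^q\ll_q(\log T/\sqrt{\log\log T})^q$ for $0<q<1$. Saksman and Webb [SW, Conjecture 1.11] conjectured a limit law. A proof by Harper, Saksman and Webb is announced in [GW]; to my knowledge it has not appeared.
- For $H=(\log T)^\theta$ with $-1<\theta<0$, Fyodorov and Keating [FK, §4(b)] predicted that $\mathcal I(H)$ splits into a log-normal factor and an uncorrelated factor behaving as for $H=1$. Arguin and Hamdan [AH, Theorem 1.3] proved the corresponding upper bound in probability, up to a constant.
- For $H\to\infty$, a transition at $\log H\asymp\sqrt{\log\log T}$ was known in random models [Ca, Ch]. For the random Euler product, Harper, Soundararajan and Xu [HSX] found the profile that appears in Theorem 1(i).

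### Results

Let $\alpha(p)$, for $p$ prime, be independent and uniform on the unit circle. Let $m_\infty$ be the limit as $y\to\infty$ of
$$\sqrt{\log\log y}\,\prod_{p\le y}\frac{1-1/p}{|1-\alpha(p)p^{-1/2-ih}|^{2}}\,dh. \tag{1}$$
The limit exists in probability against every continuous function on a compact interval ([SW]; [GW, Theorem 1.1]).

Let $\Gamma_+$ and $\Gamma_-$ be independent centred Gaussian fields with respective covariances
$$2\int_1^\infty\cos v(x-y)\,\frac{dv}v,\qquad 2\int_0^1\big[\cos v(x-y)-\cos vx-\cos vy+1\big]\frac{dv}v .$$
The field $\Gamma_-$ is smooth. Modulo additive constants, $\Gamma_++\Gamma_-$ is the scale-invariant field with covariance $-2\log|x-y|$. Let
$$\mathcal M=\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\,\exp\big(\Gamma_{+,\varepsilon}-\tfrac12\mathbb E\Gamma_{+,\varepsilon}^2\big)\,dx,$$
where $\Gamma_{+,\varepsilon}$ is a smooth mollification at scale $\varepsilon$. This critical chaos exists, is non-atomic and has full support ([DRSV]; [JSW, Theorem 5.3]).

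**Theorem 1.** As $T\to\infty$, the following hold. Measures carry the weak topology.

**(i) Long intervals.** If $H\to\infty$ and $H\le T$, then in probability
$$\frac{\mathcal I(H)}{H\log T}\sim\operatorname{erf}\Big(\frac{\log H}{2\sqrt{\log\log T}}\Big),\qquad \operatorname{erf}(y)=\frac2{\sqrt\pi}\int_0^ye^{-v^2}dv .$$
In particular, $\mathcal I(H)\sim H\log T$ in probability if and only if $\log H/\sqrt{\log\log T}\to\infty$.

**(ii) Bounded intervals.** For fixed $H\ge1$, as random measures on $[0,H]$,
$$\frac{\sqrt{\log\log T}}{\log T}\,|\zeta(\tfrac12+i\tau+ih)|^2\,dh\ \Longrightarrow\ m_\infty .$$

**(iii) Mesoscopic intervals.** Let $H\to0$ and $H\log T\to\infty$. Put $P_H=\prod_{p\le e^{1/H}}(1-p^{-1/2-i\tau})^{-1}$. Then, with measures on $[0,1]$,
$$\left(\frac{\log|P_H|}{\sqrt{\frac12\log(1/H)}},\ \frac{\sqrt{\log(H\log T)}}{H\log T}\,\frac{|\zeta(\frac12+i\tau+iHx)|^2}{|P_H|^2}\,dx\right)\Longrightarrow\big(\mathcal N,\ e^{-\gamma}e^{\Gamma_-(x)}\mathcal M(dx)\big).$$
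Here $\gamma$ is Euler's constant and $\mathcal N$ is a standard normal variable independent of $\Gamma_\pm$.

**Theorem 2.** Let $T$ tend to infinity through primes, and let $\chi$ be a uniform non-principal character modulo $T$. Theorem 1 holds for $L(\frac12+ih,\chi)$, with $\chi(p)$ in place of $p^{-i\tau}$ and with $H\le\log T$ in (i).

To my knowledge, parts (i) and (iii) and all of Theorem 2 are new. The second-moment partition function of the Dirichlet family is also studied by Atherfold [At]. Part (iii) proves the Fyodorov–Keating splitting on the whole mesoscopic range, and shows that the bound of [AH] has the right order.

Part (ii) is an independent proof of the announced result. Translation and dyadic decomposition give it on any compact interval and for $\tau$ uniform on $[0,T]$. Harper's bound supplies uniform integrability, so for $0<q<1$ we also get
$$\mathbb E\,\mathcal I(1)^q\sim\mathbb E[m_\infty([0,1])^q]\,\big(\log T/\sqrt{\log\log T}\big)^q .$$

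### Method

We follow the scheme used by Cai, Fang and Guo [CFG] for characteristic polynomials of iid matrices. One imposes a barrier and a terminal cutoff, approximates the restricted mass in $L^2$ by a function of finitely many coarse scales, and removes the barrier in probability. Barrier second moments go back to Berestycki [Be], and to Harper for Euler products. Using two barriers on long intervals follows [HSX].

Two further ideas make the scheme work for $\zeta$. First, under the barrier the approximate functional equation can be shortened to length $T^{1/2-\delta}$ at a small cost in $L^1$. The mean value theorem then replaces any twisted fourth moment of $\zeta$. Second, a Poincaré inequality and a sieve bound reduce the $L^2$ step to one-point estimates.

Besides classical tools and the existence of $m_\infty$ and $\mathcal M$, we use two results.

**(A)** [SW, Theorem 1.7]; see also [HKK]. There are independent standard complex Gaussians $\mathcal G_p$, coupled to $\alpha$, such that
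$$-\sum_{p\le y}\log(1-\alpha(p)p^{-1/2-ih})-\sum_{p\le y}\mathcal G_p\,p^{-1/2-ih}$$
converges almost surely as $y\to\infty$, uniformly for $h\in[0,1]$.

**(B)** [JS, Theorem 1.1]. Let $X_n,X_n'$ be smooth centred Gaussian fields on $[0,1]$, and let $\nu_n$ be deterministic measures. Suppose the difference of the covariances is uniformly bounded and tends to $0$ uniformly on $|x-y|>\epsilon$, for each $\epsilon>0$. If $e^{X_n'-\frac12\mathbb EX_n'^2}\nu_n$ converges in law to a non-atomic measure, then $e^{X_n-\frac12\mathbb EX_n^2}\nu_n$ converges in law to the same measure.

## 2. Notation and arithmetic input

We prove both theorems together. In the long regime we assume $H\le\log T$ until Section 9. Put
$$L=\log T,\quad \eta=\min(H,1),\quad \ell=\max(H,1),\quad \Lambda=\eta L,$$
$$m=\lfloor\log\Lambda-30\log\log\Lambda\rfloor,\quad X=\exp(e^m/\eta),\quad u=L/\log X=\Lambda e^{-m}\asymp m^{30}.$$
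Thus $m\to\infty$, $\ell\le\Lambda\le e^{2m}$ and $e^m\le L$. Let $\mathcal L(x)$ denote $\zeta(\frac12+i\tau+i\eta x)$ or $L(\frac12+i\eta x,\chi)$, for $x\in[0,\ell]$.

We write $\mathbb P,\mathbb E,\|\cdot\|_q$ for the model in which the $\alpha(p)$ are independent and uniform. We write $\mathbb P_T,\mathbb E_T$ for the arithmetic model, in which $\alpha(p)=p^{-i\tau}$, or $\alpha(p)=\chi(p)$ with $\alpha(T)=1$. Extend $\alpha$ completely multiplicatively and put $\alpha_x(n)=\alpha(n)n^{-i\eta x}$. A *polynomial of length $N$* is a sum $\sum_{n\le N}a_n\alpha(n)$. An integer is *$y$-rough* if it has no prime factor $\le y$; *rough* means $X$-rough.

Let $\mathcal P_j=\{p:e^{j-1}<\eta\log p\le e^j\}$ for $j\in\mathbb Z$. When $\eta=1$ we move the prime $2$ into $\mathcal P_1$, so that $\mathcal P_j=\emptyset$ for $j\le0$. For $1\le j\le m$, with products over $\mathcal P_1\cup\dots\cup\mathcal P_j$, set
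$$F_j(x)=\prod\Big(1-\frac{\alpha_x(p)}{\sqrt p}\Big)^{-1},\quad Z_j=\prod\Big(1-\frac1p\Big)^{-1},\quad \rho_j=\frac{|F_j|^2}{Z_j},\quad S_j=\log\frac{\rho_j}{Z_j}.$$
Let $F_-$ and $Z_-$ be the same products over $\bigcup_{j\le0}\mathcal P_j$, and put $\kappa=Z_-/L$. By Mertens' estimates, $Z_j\asymp e^j$, $Z_-\asymp1/\eta$ and $\kappa Z_m\asymp1/u$. Also $\sum_{p\in\mathcal P_j}1/p\ll1$, and $\sum_{\eta\log p\le e^j}(\eta\log p)^r/p\ll e^{rj}$ for $r=1,2$.

Let $\mathbb Q_x=\rho_m(x)\mathbb P$. Under $\mathbb Q_x$ the $\alpha(p)$ are independent, with densities $1+O(p^{-1/2})$. Hoeffding's inequality gives the following fact.

**(H)** Let $h_p$ be a function of $\alpha(p)$ with $\mathbb Eh_p=0$ and $|h_p|\le c_p/\sqrt p$. Under $\mathbb P$ and under every $\mathbb Q_x$, the sum $\sum h_p$ has mean $O(\sum c_p/p)$ and is sub-Gaussian with variance proxy $O(\sum c_p^2/p)$.

For $p\in\mathcal P_1\cup\dots\cup\mathcal P_m$, the $\mathbb Q_x$-density of $\alpha_x(p)$ is a Poisson kernel. So $\alpha_x(p)$ has the law of $(z+p^{-1/2})/(1+zp^{-1/2})$ with $z$ uniform on the circle. Its contribution to $S_j(x)$ then has the law of $\log|1+zp^{-1/2}|^2$, with mean $0$ and variance $2/p+O(p^{-2})$.

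Hence, under $\mathbb Q_x$, $(S_j(x))_j$ is a centred random walk whose law does not depend on $x$. Its steps are independent and uniformly sub-Gaussian, their variances are bounded below, and $\operatorname{Var}(S_j-S_i)=2(j-i)+O(1)$. We drop $x$ when only this law matters.

A *cutoff* is a smooth function $V:[0,\infty)\to[0,1]$ vanishing beyond $0.6$. Put
$$A_V(x)=\sum_nV(\log n/L)\,\alpha_x(n)n^{-1/2}.$$
For $0<\delta<1/20$, fix a nonincreasing cutoff $V_0$ that equals $1$ on $[0,\frac12-\delta]$ and satisfies $V_0(v)+V_0(1-v)=1$ on $[0,1]$.

**Lemma 1.**

(a) If $D_1,D_2$ have length $N<T$, then $|\mathbb E_TD_1\overline{D_2}-\mathbb ED_1\overline{D_2}|\ll(N/T)\|D_1\|_2\|D_2\|_2$.

(b) On $[0,\ell]$ we have $\mathcal L=A_{V_0}+e^{-i\Lambda x}\Delta\,\overline{A_{V_0}}+\mathcal E$, where $|\Delta|=1$, $|\Delta'|\ll m$ and $\mathbb E_T|\mathcal E(x)|^2\ll_\delta m^2/L$.

*Proof.* (a) For $\zeta$, polarize the Montgomery–Vaughan mean value theorem. For characters, use orthogonality and bound the principal term by Cauchy–Schwarz.

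(b) Let $t=\tau+\eta x$ and $|v-\frac12|\le\delta$. The approximate functional equation [Ti, Theorem 4.13] gives
$$\zeta(\tfrac12+it)=\sum_{n\le T^v}n^{-1/2-it}+e^{-i\vartheta(t)}\sum_{n\le t/(2\pi T^v)}n^{-1/2+it}+O(T^{-1/5}),$$
where $\vartheta$ is real and $\vartheta'(t)=L+O(1)$. Average over $v$ with density $-V_0'$, and extend $V_0$ by $1$ to negative arguments. The two sums acquire the weights $V_0(\log n/L)$ and $V_0(\log n/L-s_t)$, where $|s_t|\le2/L$. Replacing $s_t$ by $0$ costs at most
$$\int_{|s|\le2/L}\Big|\sum_nV_0'(\log n/L-s)n^{-1/2-it}\Big|\,ds .$$
By (a), this has mean square $O_\delta(1/L)$.

For characters, put $h=\eta x$. By [IK, Theorem 5.3 and Proposition 5.4], the analogous identity holds exactly with smooth weights $W_\pm$ evaluated at $n/T^v$ and $n/T^{1-v}$. They depend only on $h$ and the parity of $\chi$, and they satisfy
$$W_\pm(y)=1+O(y^{1/6}),\qquad W_\pm(y)\ll_A(1+y/(3+h))^{-A}.$$
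The dual sum is multiplied by $T^{-ih}$ times a unimodular function of $h$ with derivative $O(\log(3+h))=O(m)$.

After averaging over $v$, both weights equal $V_0(\log n/L)+O_\delta(m/L)$, and the terms $n>T^{0.6}$ are negligible. Apply (a) to the error for each parity. ∎

## 3. Random walk estimates

**Lemma 2.** Let $S_n=\xi_1+\dots+\xi_n$ have independent centred steps with $\operatorname{Var}\xi_i\ge c$ and $\mathbb Ee^{\lambda\xi_i}\le e^{C\lambda^2}$ for all real $\lambda$. Let $\mathcal A_n(\beta)=\{S_i\le\beta\text{ for }0\le i\le n\}$. Uniformly for $a,\beta,n\ge0$:

(a) $\sum_{i\ge0}\mathbb P(\mathcal A_i(\beta),S_i\ge\beta-a)\ll(1+a)^2$.

(b) $\mathbb P(\mathcal A_n(\beta))\ll(1+\beta)(n+1)^{-1/2}$.

(c) $\mathbb P(\mathcal A_n(\beta),S_n\ge\beta-a)\ll(1+\beta)(1+a)^2(n+1)^{-3/2}$.

(d) $\mathbb E[1+|S_{n+1}-\beta|;\ \mathcal A_n(\beta),S_{n+1}\ge\beta-3]\ll(1+\beta)(n+1)^{-3/2}$.

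(e) If $\operatorname{Var}S_n=2n+O(1)$, then $\mathbb P(\mathcal A_n(\beta))\sim\operatorname{erf}(\beta/(2\sqrt n))$ uniformly as $\beta,n\to\infty$.

*Proof.* (a) By Berry–Esseen, a walk at height at least $\beta-a$ exceeds $\beta$ after $O((1+a)^2)$ further steps with probability at least $1/3$. So the number of visits is dominated by $O((1+a)^2)$ times a geometric variable.

(b) Let $\sigma$ be the first time the walk exceeds $\beta$. Decompose according to the position just before $\sigma$. Part (a) and the Gaussian tails give $\mathbb E[S_\sigma-\beta;\sigma<\infty]\ll1$. Optional stopping then gives $\mathbb E[\beta-S_n;\mathcal A_n(\beta)]\le\beta+O(1)$.

Both $(\beta-S_n)_+$ and $\mathbf 1_{\mathcal A_n(\beta)}$ are nonincreasing in each step. By Harris' inequality, the last expectation is at least $\mathbb E(\beta-S_n)_+\,\mathbb P(\mathcal A_n(\beta))\gg\sqrt n\,\mathbb P(\mathcal A_n(\beta))$.

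(c) Split the steps into thirds. The first third stays below $\beta$. The last third, reversed and negated, stays below $a$. Apply (b) to each. Given these two thirds, the sum of the middle third lies in a fixed interval of length $a$. By Berry–Esseen this has probability $O((1+a)/\sqrt{n+1})$.

(d) Decompose according to $S_n$, and use (c) and the tail of $\xi_{n+1}$.

(e) Apply Berry–Esseen after time $\sigma$:
$$\mathbb P(S_n>\beta)=\tfrac12\mathbb P(\sigma\le n)+O\Big(\mathbb E\Big[\frac{1+S_\sigma-\beta}{\sqrt{n-\sigma+1}};\sigma\le n\Big]\Big).$$
The range $\sigma\le n/2$ contributes $O(n^{-1/2})$ to the error. By (d), the rest contributes $O((1+\beta)/n)$. Hence
$$\mathbb P(\mathcal A_n(\beta))=\operatorname{erf}(\beta/(2\sqrt n))+O(n^{-1/2}+\beta/n).$$
This proves (e) for $\beta\le n^{3/4}$. Larger $\beta$ follow by monotonicity. ∎

## 4. Transfer between the two models

Fix a nonincreasing $\psi:\mathbb R\to[0,1]$ with $\psi=1$ on $(-\infty,0]$, $\psi=0$ on $[1,\infty)$, and $|\psi^{(r)}|\le C^rr!^2$ for all $r\ge0$. For example, take $-\psi'$ proportional to $e^{-1/(s(1-s))}$ on $(0,1)$.

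A *form* is one of the variables $S_j(x)$, with $1\le j\le m$ and $x\in\mathbb R$. In the mesoscopic regime we also allow the forms
$$\Gamma_T(x)=\log|F_-(x)/F_-(0)|^2\quad(0\le x\le1),\qquad \mathcal N_T=\frac{\log|F_-(0)|}{\sqrt{\frac12\log(1/\eta)}} .$$
For a fixed constant $C$, a *weight* is a product of at most $Cm$ factors $g(\lambda)$, where $\lambda$ is a form and
$$\sup|g^{(r)}|\le e^{Cm}(Cm)^rr!^2\qquad(r\ge0). \tag{2}$$

**Lemma 3.** Fix $C,\delta>0$. If $G$ is a weight and $D$ is a polynomial of length at most $T^{1-\delta}$ with $\|D\|_4\le e^{Cm}$, then
$$\mathbb E_T[G|D|^2]=\mathbb E[G|D|^2]+O_{C,\delta}(e^{-m^2}).$$

*Proof.* We use Fourier and Taylor expansion, as in [H2]. Write $G=\prod_ig_i(\lambda_i)$.

Discard the prime powers $p^r$ with $r>m^4$ from the logarithms. This gives $\lambda_i=\operatorname{Re}P_i+O(2^{-m^4/2})$, where $P_i$ has length at most $X^{m^4}$. By (H), $\|P_i\|_q\ll m\sqrt q$ for $q\ge2$. We make four replacements.

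1. Replace $\lambda_i$ by $\operatorname{Re}P_i$. The error is $O(e^{-m^3})$ uniformly.

2. Multiply $g_i(s)$ by $\psi(s-m^4)\psi(-s-m^4)$. The error is at most $e^{O(m^2)}\sum_i(m^{-4}\operatorname{Re}P_i)^{2m^3}$, which has $L^2(\mathbb P)$ norm $O(e^{-m^3})$.

3. By (2), the Fourier transforms of the new factors are bounded by $\exp(O(m)-c\sqrt{|\xi|/m})$. Restrict each Fourier integral to $|\xi_i|\le m^8$, with uniform error $O(e^{-m^3})$. What remains is $\int e^{i\operatorname{Re}P_\xi}\,d\mu(\xi)$. Here $\mu$ has total variation $e^{O(m^2)}$, and $P_\xi=\sum\xi_iP_i$ satisfies $\|P_\xi\|_q\ll m^{10}\sqrt q$.

4. Replace the exponential by its Taylor polynomial of degree $2N-1$, with $N=m^{21}$. The remainder is at most $(\operatorname{Re}P_\xi)^{2N}/(2N)!$. Its $L^2(\mathbb P)$ norm is at most $(Cm^{10}/\sqrt N)^{2N}\le e^{-N}$.

Thus $|G-\Pi|\le\Pi'$ for every $\alpha$, where $\|\Pi'\|_2\ll e^{-m^3/2}$. Both $\Pi$ and $\Pi'$ are superpositions, of total mass $e^{O(m^2)}$, of powers $(\operatorname{Re}P)^r$. In these powers $r\le2N$, $P$ has length at most $X^{m^4}$, and $\|P\|_q\ll m^{10}\sqrt q$.

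Now expand
$$(\operatorname{Re}P)^r|D|^2=2^{-r}\sum_i\binom ri\,P^iD\,\overline{P^{r-i}D}.$$
Since $u\asymp m^{30}$, all these polynomials have length at most $X^{2m^{25}}T^{1-\delta}\le T^{1-\delta/2}$. By Lemma 1(a) and Hölder's inequality, the two expectations of this expression differ by $O(T^{-\delta/2}e^{m^{22}})$. This is $O(e^{-m^3})$, because $L\ge e^m$.

So the expectations of $\Pi|D|^2$ and of $\Pi'|D|^2$ agree in the two models up to $O(e^{-m^2})$. Finally, $\mathbb E[\Pi'|D|^2]\le\|\Pi'\|_2\|D\|_4^2\ll e^{-m^2}$. ∎

## 5. Factorization

We first remove the primes $p\le e^{1/H}$ in the mesoscopic regime, using a mollifier of the type in [RS]. In the other regimes $M=F_-=1$.

**Lemma 4.** There is a polynomial $M(x)=\sum\mu_n\alpha_x(n)n^{-1/2}$ with $|\mu_n|\le1$, supported on integers $n$ built from primes in $\bigcup_{j\le0}\mathcal P_j$ with $\eta\log n\ll m$, such that $\|M(x)F_-(x)-1\|_4\ll e^{-m}$. Moreover $\sup_{[0,\ell]}|MF_--1|\to0$ in $\mathbb P_T$-probability.

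*Proof.* For $j\le0$ put
$$P_j=\sum_{p\in\mathcal P_j}\frac{\alpha_x(p)}{\sqrt p},\qquad E_j(z)=\prod_{p\in\mathcal P_j}\Big(1-\frac{z\alpha_x(p)}{\sqrt p}\Big),\qquad N_j=m(1+|j|)^2.$$
Let $M_j$ be the Taylor polynomial of $E_j$ of degree $N_j$, evaluated at $z=1$, and let $M=\prod_jM_j$. The support claim holds because $\sum_jN_je^j\ll m$.

From $|1+y|\le\exp(\operatorname{Re}y+|y|^2/2)$ we get $|E_j(z)|\ll e^{e|P_j|}$ on $|z|=e$. Also $|E_j(1)|^{-1}\ll e^{|P_j|}$. By Cauchy's estimate,
$$|M_j/E_j(1)-1|\ll\exp(4|P_j|-N_j).$$

Under $\mathbb P$ the $P_j$ are independent and uniformly sub-Gaussian. Expanding the product gives $\|MF_--1\|_4\le\prod_j(1+Ce^{-N_j})-1\ll e^{-m}$.

Under $\mathbb P_T$, Lemma 1(a) gives $\mathbb E_T\sup_{[0,1]}|P_j|^2\ll\int_0^1\mathbb E_T(|P_j|^2+|P_j'|^2)\ll1$. So, with probability $1-O(m^{-2})$, we have $\sup|P_j|\le N_j/8$ for all $j$. On this event $\sup|MF_--1|\ll e^{-m/2}$. ∎

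Let $\widetilde F$ be the part of the Dirichlet series $F_m$ supported on integers with at most $m^3$ prime factors, counted with multiplicity. For a cutoff $V$ define
$$R_V(x)=\sum_{n\text{ rough}}V\Big(\frac{\log n}L\Big)\frac{\alpha_x(n)}{\sqrt n},\qquad D_V=\sqrt\kappa\,\widetilde FR_V,\qquad c_V=\kappa Z_m\|R_V\|_2^2 .$$
If $V$ vanishes beyond $v$, then $D_V$ and $MA_V$ have length at most $T^{v+o(1)}$.

**Lemma 5.** For fixed $V$ and $q$, uniformly for $x\in\mathbb R$:

(a) $\|F_m-\widetilde F\|_q\ll e^{-m^3/10}$, the $L^q$ norms of $F_m,R_V,D_V$ are at most $e^{O(m)}$, and $c_V\to\int_0^\infty V^2$.

(b) $\mathbb E_T|\sqrt\kappa\,MA_V(x)-D_V(x)|^2\ll_Vu^{-2}$.

(c) If $G$ is a weight built from the $S_j$ and $|G|\le1$, then $\mathbb E_T[G|D_V(x)|^2]=c_V\mathbb E_{\mathbb Q_x}G+O(e^{-m^2})$.

*Proof.* (a) Replace each $\alpha_x(p)$ in $F_m$ by $z\alpha_x(p)$, with $|z|\le6/5$. By (H), the result has $L^q$ norm at most $e^{O(m)}$. Cauchy's estimate in $z$ gives the first claim. With $d_r$ the $r$-fold divisor function,
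$$\|R_V\|_{2r}^{2r}\le\prod_{X<p\le T}\sum_{i\ge0}d_r(p^i)^2p^{-i}\ll_ru^{r^2}.$$

By the fundamental lemma of the sieve, the number of rough $n\le y$ is $(1+o(1))y/(Z_-Z_m)$, uniformly for $y\ge X^{\sqrt u}$. The rough $n\le X^{\sqrt u}$ have $\sum1/n\ll\sqrt u=o(u)$. Partial summation gives the limit of $c_V$.

(b) Let $F=F_-F_m$. For real $y$, (H) gives $\|(F'/F)(x+y)\|_{L^8(\mathbb Q_x)}\ll e^m$. Apply (H) also to $\log|F(x+y)/F(x)|$, with $c_p\ll\min(1,\eta|y|\log p)$. Since $\sum_{p\le X}c_p/p\ll\log(2+e^m|y|)$, we get $\|F(x+y)/F(x)\|_{L^8(\mathbb Q_x)}\ll(2+e^m|y|)^C$. Integrating $F'$ yields
$$\|F(x+y)/F(x)-1\|_{L^4(\mathbb Q_x)}\ll e^m|y|(2+e^m|y|)^C .$$
The variable $MF_-$ has the same law under $\mathbb P$ and $\mathbb Q_x$. Hence, by Lemma 4 and Cauchy–Schwarz,
$$\|M(x)(F(x+y)-F(x))\|_2\ll\sqrt{Z_m}\;e^m|y|(2+e^m|y|)^C. \tag{3}$$

Extend $V$ to a function in $C_c^\infty(\mathbb R)$ and write $V(v)=\int\check V(\xi)e^{-i\xi v}d\xi$. Factoring each integer into its $X$-smooth and rough parts gives
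$$A_V(x)-F(x)R_V(x)=\sum_{n\le T\text{ rough}}\frac{\alpha_x(n)}{\sqrt n}\int\check V(\xi)n^{-i\xi/L}\big[F(x+\xi/\Lambda)-F(x)\big]d\xi .$$
The rough $\alpha_x(n)$ are orthonormal and independent of $M$ and $F$, and $\sum_{n\le T\text{ rough}}1/n\ll u$. By (3),
$$\kappa\|M(A_V-FR_V)\|_2^2\ll_V\kappa uZ_m\,u^{-2}\ll u^{-2}.$$
Next, $MFR_V-\widetilde FR_V=(MF_--1)F_mR_V+(F_m-\widetilde F)R_V$. By independence, its $L^2$ norm is $O(\kappa^{-1/2}e^{-m})$. Lemma 1(a) transfers these bounds to $\mathbb E_T$.

(c) Apply Lemma 3, replace $\widetilde F$ by $F_m$ using (a), and use the independence of $R_V$. ∎

## 6. Barriers

Let $K\ge1$ be a fixed parameter, and put $b=\log\ell$ and $d=m^{1/10}$. In the bounded and mesoscopic regimes set
$$B^+=B=K,\qquad\omega=m^{-1/2}.$$
In the long regime set
$$B^+=b+\sqrt b,\qquad B=b-\sqrt b,\qquad\omega=\operatorname{erf}\big(b/(2\sqrt m)\big).$$
The total mass will have size $\Theta=\ell\omega$. In every regime, for large $T$,
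$$0\le B\le B^+\le3m,\qquad m^{-1/2}\ll\min\Big(1,\frac{1+B^+}{\sqrt m}\Big)\ll_K\omega,\qquad\frac{\ell e^B(1+B)}m\ll_K\Theta^2. \tag{4}$$

Define the weights
$$w^+(x)=\prod_{j=1}^m\psi(S_j(x)-B^+),\qquad w(x)=\psi(S_m(x)-B+d)\prod_{j=1}^m\psi(S_j(x)-B).$$
Then $0\le w\le w^+\le1$. The first factor of $w$ is the terminal cutoff.

**Lemma 6.**

(a) $\mathbb E_{\mathbb Q}w^+\ll_K\omega$ and $\mathbb E_{\mathbb Q}(w^+-w)=o(\omega)$. In the long regime, $\mathbb E_{\mathbb Q}w\sim\omega$.

(b) $\|w^+(x')-w^+(x)\|_{L^2(\mathbb Q_x)}\ll e^m|x'-x|$.

(c) Under both $\mathbb P$ and $\mathbb P_T$, the probability that $w^+\ne1$ somewhere on $[0,\ell]$ is $O(\ell(1+B^+)e^{-B^+})+o(1)$.

*Proof.* (a) The first bound follows from Lemma 2(b) and (4). By Lemma 2(c), the terminal cutoff changes the expectation by $O((1+B)d^2m^{-3/2})=o(\omega)$. This completes the proof when $B=B^+$.

In the long regime, omit the terminal cutoff. Both expectations then lie between $\mathbb Q(\mathcal A_m(B))$ and $\mathbb Q(\mathcal A_m(B^++1))$. Both bounds are asymptotic to $\omega$, by Lemma 2(e) and the concavity of erf.

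(b) By (H), $\|S_j'(y)\|_{L^2(\mathbb Q_x)}\ll e^j$ for all $y$. Integrate and sum over $j$.

(c) Suppose $j$ is the least index with $\max_{[0,\ell]}S_j>B^+$. Then $\psi(S_i-B^+)=1$ on $[0,\ell]$ for all $i<j$, and $h=1-\psi(S_j-B^++1)$ attains the value $1$. Since $\ell\ge1$, we have $1\le\int_0^\ell(h+|h'|)$.

Moreover $|S_j'|\ll1+|D_j|$, where
$$D_j(x)=\sum_{p\in\mathcal P_1\cup\dots\cup\mathcal P_j}\eta\log p\,\big(\alpha_x(p)p^{-1/2}+\alpha_x(p)^2p^{-1}\big).$$
It follows that
$$1\ll e^j\int_0^\ell G_j\,(1+|e^{-j}D_j|^2)\,dx,\qquad G_j=\big(1-\psi(S_j-B^++2)\big)\prod_{i<j}\psi(S_i-B^+).$$

On the support of $G_j$ we have $\rho_j=Z_je^{S_j}\gg e^{j+B^+}$. By Lemma 2(d), this support has $\mathbb Q$-probability $O((1+B^+)j^{-3/2})$. By (H), $e^{-j}D_j$ has bounded moments under $\mathbb Q$. Changing measure and using Hölder's inequality,
$$e^j\,\mathbb E\big[G_j(1+|e^{-j}D_j|^2)\big]\ll e^{-B^+}\big((1+B^+)j^{-3/2}\big)^{5/6}.$$
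Integrate over $x$ and sum over $j$. By Lemma 3, passing to $\mathbb P_T$ adds $O(\ell e^me^{-m^2})=o(1)$. ∎

## 7. Approximation by finitely many scales

Write $\hat g(\xi)=\int g(x)e^{-i\xi x}dx$.

**Lemma 7.** If $y\ge2$ and $g\in L^2$ is supported in $[0,\ell]$, then
$$\sum_{\substack{n>1\\ y\text{-rough}}}\frac{|\hat g(\eta\log n)|^2}n\ll\frac{1+\ell/\sqrt y}{\eta\log y}\int|g|^2 .$$

*Proof.* Split the support and apply Cauchy–Schwarz. At the cost of the factor $1+\ell/\sqrt y$, we may then assume, after a translation, that $g$ is supported in $[0,\ell']$, where $\ell'=\min(\ell,\sqrt y)$.

Let $\mathcal J_i=[i/\ell',(i+1)/\ell']$. The $n>y$ with $\eta\log n\in\mathcal J_i$ are covered by $O(1/\eta)$ intervals $[v,v+v/\ell']$ with $v\ge y$. Each has length at least $\sqrt y$, so by the upper bound sieve it contains $O(v/(\ell'\log y))$ $y$-rough integers. Hence the sum of $1/n$ over these $y$-rough $n$ is $O(1/(\eta\ell'\log y))$.

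By the Sobolev inequality and Plancherel's theorem,
$$\sum_i\sup_{\mathcal J_i}|\hat g|^2\ll\int\big(\ell'|\hat g|^2+|\hat g'|^2/\ell'\big)\ll\ell'\int|g|^2 .$$
Multiply the two bounds. ∎

Fix a real $f_0\in C^1[0,1]$; constants may now depend on it. Let $f(x)=f_0(x/\ell)$ on $[0,\ell]$ and $f=0$ elsewhere. Let $\mathcal F_j$ be generated by the $\alpha(p)$ with $p\in\bigcup_{i\le j}\mathcal P_i$. Put
$$\phi_j(s)=\mathbb E_{\mathbb Q}\Big[\psi(s+S_m-S_j-B+d)\prod_{i=j}^m\psi(s+S_i-S_j-B)\Big],$$
$$U_j(x)=\mathbb E[\rho_m(x)w(x)\mid\mathcal F_j]=Z_je^{S_j}\phi_j(S_j)\prod_{i<j}\psi(S_i-B),\qquad Y_j=\int fU_j\,dx.$$
The explicit formula defines $U_j$ and $Y_j$ under $\mathbb P_T$ as well. By Leibniz' rule, $|\phi_j^{(r)}|\le(Cm)^rr!^2$. Since $\phi_j$ vanishes beyond $B+1$, each $U_j(x)$ is a weight.

We claim that
$$\phi_j(s)+|\phi_j'(s)|\ll\mathbf 1_{s\le B+1}\min\Big(1,\frac{2+B-s}{\sqrt{m-j+1}}\Big). \tag{5}$$
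Let $\beta=B+1-s$ and $n=m-j$, and consider the walk $\tilde S_i=S_{j+i}-S_j$. The left side of (5) is at most a constant times
$$\mathbb Q(\mathcal A_n(\beta))+\sum_{i=0}^n\mathbb Q(\mathcal A_n(\beta),\tilde S_i\ge\beta-1).$$
This is $O(1)$ by Lemma 2(a). By Lemma 2(b),(c), the $i$th summand is $O((1+\beta)(i+1)^{-3/2}(n-i+1)^{-1/2})$. So the whole expression is also $O((1+\beta)/\sqrt{n+1})$, which proves (5).

**Lemma 8.** For fixed $k\ge1$, $\limsup_T\Theta^{-2}\mathbb E(Y_m-Y_k)^2\ll_Kk^{-1/2}$.

*Proof.* Let $j\ge2$, put $y_j=\exp(e^{j-1}/\eta)$, and write $\alpha(p)=e^{i\theta_p}$. For $p\in\mathcal P_j$,
$$\partial_{\theta_p}S_j(x)=-2p^{-1/2}\operatorname{Im}\alpha_x(p)+O(1/p).$$
Put $g_j=f\rho_j\,(\phi_j+\phi_j')(S_j)\prod_{i<j}\psi(S_i-B)$. Then
$$|\partial_{\theta_p}Y_j|^2\ll\frac{|\hat g_j(\eta\log p)|^2}p+\frac{\ell}{p^2}\int g_j^2 .$$

Conditionally on $\mathcal F_{j-1}$, apply the Poincaré inequality on the torus, $\operatorname{Var}Y\le\sum_p\mathbb E|\partial_{\theta_p}Y|^2$. The primes in $\mathcal P_j$ are $y_j$-rough, so Lemma 7 gives
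$$\mathbb E(Y_j-Y_{j-1})^2\ll\Big(1+\frac\ell{\sqrt{y_j}}\Big)e^{-j}\int_0^\ell\mathbb Eg_j(x)^2\,dx. \tag{6}$$

We bound $\mathbb Eg_j^2$ in two ways. Since $e^{-j}\rho_j\asymp e^{S_j}$, (5) and Lemma 2(c) give
$$e^{-j}\mathbb Eg_j^2\ll\frac{\mathbb E_{\mathbb Q}[e^{S_j}(2+B-S_j)^2;\mathcal A_j(B+1)]}{m-j+1}\ll\frac{e^B(1+B)}{j^{3/2}(m-j+1)} .$$
Also $j(m-j+1)\ge m$. So by (4), the right side of (5) is $O_K(\sqrt j\,(1+|s|)\,\omega)$. With (H) this gives $\mathbb Eg_j^2\ll_Ke^{Cj}\omega^2$.

In (6), use the first bound for the term $1$ and the second for the term $\ell/\sqrt{y_j}$. Martingale differences are orthogonal, so
$$\mathbb E(Y_m-Y_k)^2\ll_K\frac{\ell e^B(1+B)}m\Big(k^{-1/2}+\frac{\log m}{\sqrt m}\Big)+\Theta^2\sum_{j>k}\exp\big(Cj-\tfrac12e^{j-1}\big).$$
Now apply (4). ∎

**Lemma 9.** Let $V$ be a cutoff vanishing beyond $\frac12-\delta$. For fixed $k$,
$$\limsup_T\,\Theta^{-2}\,\mathbb E_T\Big(\int fw|D_V|^2dx-c_VY_k\Big)^2\ll_Kk^{-1/2},$$
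with a constant independent of $V$ and $\delta$.

*Proof.* Expand the square. Each term is an integral over $[0,\ell]^2$ of a weight times $|D|^2$, where $D$ is $1$, $D_V(x)$ or $D_V(x)D_V(x')$. These have length at most $T^{1-\delta}$. By Lemma 3 we may replace $\mathbb E_T$ by $\mathbb E$. By Lemma 5(a) we may then replace $|D_V|^2$ by $\kappa Z_m\rho_m|R_V|^2$. Both steps cost $o(\Theta^2)$.

Let $g=fw\rho_m$, which is $\mathcal F_m$-measurable. Write
$$|R_V(x)|^2=\sum\frac{c(n,n')}{\sqrt{nn'}}\,\alpha_x(n)\overline{\alpha_x(n')} .$$
The sum is over coprime rough $n,n'\le T$, and $|c(n,n')|\le\sum_{r\le T\text{ rough}}1/r\ll u$. The term $n=n'=1$ contributes $c_VY_m$ to $\kappa Z_m\int g|R_V|^2$. The other terms are orthogonal given $\mathcal F_m$.

By symmetry assume $n>1$. For each $n'$, apply Lemma 7 with $y=X$ to the function $g(x)n'^{\,i\eta x}$. Since $\ell\le\sqrt X$ and $\kappa Z_m\asymp1/u$, we obtain
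$$\mathbb E\Big(\kappa Z_m\int g|R_V|^2-c_VY_m\Big)^2\ll ue^{-m}\,\mathbb E\int g^2\ll u\ell\,\mathbb E_{\mathbb Q}[w^2e^{S_m}]\ll u\ell e^{B-d}.$$
This is $o(\Theta^2)$, by (4) and because $ue^{-d}=o(1/m)$. Since $\limsup c_V\le1$, Lemma 8 finishes the proof. ∎

## 8. The comparison

Put
$$I=\kappa\int f\,|M\mathcal L|^2dx,\qquad J=\int f\rho_m\,dx .$$

**Proposition 10.** For every $\varepsilon>0$ there are $K$ and $k$ such that, for all large $T$,
$$\mathbb P_T(|I-Y_k|>\varepsilon\Theta)\le\varepsilon,\qquad\mathbb P(|J-Y_k|>\varepsilon\Theta)\le\varepsilon .$$

*Proof.* Choose $K$ so that the bound in Lemma 6(c) is eventually below $\varepsilon/4$. Outside that event we may insert $w^+$ into $I$ and $J$. The claim for $J$ then follows from Lemmas 6(a) and 8, for all large $k$.

For $I$, write $V_0=V_1+V_2$, where the cutoff $V_1$ equals $1$ on $[0,\frac12-2\delta]$ and vanishes beyond $\frac12-\delta$. Then $V_2$ is a cutoff, $\int V_2^2\le3\delta$, and $|2\int V_1^2-1|\le4\delta$. Abbreviate $A_i=A_{V_i}$. By Lemma 1(b), $\sqrt\kappa M\mathcal L=W_1+W_2+W_3$, where
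$$W_i=\sqrt\kappa M\big(A_i+e^{-i\Lambda x}\Delta\overline{A_i}\big)\quad(i=1,2),\qquad W_3=\sqrt\kappa M\mathcal E .$$

*Step 1: shortening the sum.* Lemmas 5 and 6(a) give, with constants independent of $\delta$,
$$\limsup_T\Theta^{-1}\mathbb E_T\int_0^\ell w^+|W_1|^2\ll_K1,\qquad\limsup_T\Theta^{-1}\mathbb E_T\int_0^\ell w^+|W_2|^2\ll_K\delta .$$
The Sobolev inequality and Lemmas 1(a) and 4 give $\mathbb E_T\sup_{[0,\ell]}|M|^2\ll m^2Z_-$. Hence $\int_0^\ell|W_3|^2=O(\ell m^4/\Lambda^2)=o(\Theta)$ in probability.

By Cauchy–Schwarz in $L^2(w^+dx)$, we conclude that
$$\Theta^{-1}\Big(\kappa\int fw^+|M\mathcal L|^2-\int fw^+|W_1|^2\Big)\to0 \tag{7}$$
in probability, as $T\to\infty$ and then $\delta\to0$.

*Step 2: the cross term.* With $g=f\overline\Delta w^+$, extended by zero, we have
$$\int fw^+|W_1|^2=2\kappa\int fw^+|MA_1|^2+2\operatorname{Re}\mathcal C,\qquad\mathcal C=\kappa\int g(x)\,e^{i\Lambda x}|M|^2A_1^2\,dx .$$
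All frequencies of the trigonometric polynomial $e^{i\Lambda x}|M|^2A_1^2$ are at least $2\delta\Lambda-O(m)\ge\delta\Lambda$.

Take a Schwartz function $\Phi$ with $\int\Phi=1$ and $\hat\Phi$ supported in $(-1,1)$. Write $x'=x-y/(\delta\Lambda)$. The function $x\mapsto\int\Phi(y)g(x')\,dy$ has spectrum in $(-\delta\Lambda,\delta\Lambda)$, so it integrates to zero against that polynomial. Therefore
$$|\mathcal C|\le\iint|\Phi(y)|\,|g(x)-g(x')|\,\kappa|MA_1(x)|^2\,dx\,dy .$$

If $x,x'\in[0,\ell]$, then $|g(x)-g(x')|\ll m|x-x'|+|w^+(x)-w^+(x')|$. The set of $x$ for which exactly one of $x,x'$ lies in $[0,\ell]$ has measure at most $2|y|/(\delta\Lambda)$.

By Lemma 5, $\mathbb E_T\,\kappa|MA_1(x)|^2\ll1$ for all real $x$. By Lemmas 5 and 6(b),
$$\mathbb E_T\big[\kappa|MA_1(x)|^2(w^+(x)-w^+(x'))^2\big]\ll_\delta e^{2m}|x-x'|^2+u^{-2}\ll_\delta(1+y^2)u^{-2}.$$
Cauchy–Schwarz now gives $\mathbb E_T|\mathcal C|\ll_\delta\ell/u=o(\Theta)$.

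*Step 3: the main term.* By Lemmas 5 and 6(a),
$$\mathbb E_T\Big|\kappa\int fw^+|MA_1|^2-\int fw|D_{V_1}|^2\Big|=o(\Theta).$$
Lemma 9 replaces the last integral by $c_{V_1}Y_k$, with an $L^2$ error of $O_K(k^{-1/4}\Theta)$. Finally, $2c_{V_1}=1+O(\delta)+o(1)$, and $\mathbb E_T|Y_k|\ll_K\Theta$ by Lemmas 3 and 6(a).

Combine these estimates with (7) and Step 2, choosing first $k$ large and then $\delta$ small. ∎

## 9. Proof of Theorems 1 and 2

### Long intervals

Take $f_0=1$ and fix $k$. Since $\eta=1$, the variables $S_1,\dots,S_k$ are bounded independently of $T$, while $B\to\infty$. Apply the proof of Lemma 6(a) to the walk $S_{k+i}-S_k$. It shows that $\phi_k(s)\sim\omega$, uniformly for bounded $s$. Hence, uniformly in $\alpha$,
$$\frac{Y_k}\Theta=\frac{1+o(1)}\ell\int_0^\ell\rho_k(x)\,dx\longrightarrow1 .$$
The limit holds because $\rho_k(x)$ is a fixed absolutely convergent sum of terms $\alpha_x(n)\overline{\alpha_x(n')}$, over coprime $n,n'$, with constant term $1$.

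By Proposition 10, $I/\Theta\to1$ in probability. Here $I=\mathcal I(H)/L$ and $m\sim\log\log T$. This proves (i) for $H\le L$, in both families.

For $\zeta$ and $L<H\le T$, let $H_0=\sqrt L$. The nonnegative variable $\mathcal I(H_0)/(H_0L)$ tends to $1$ in probability, and its mean tends to $1$. So it tends to $1$ in $L^1$. The same holds for $\tau$ uniform on $[2T,4T]$. Splitting $[0,H]$ into intervals of length $H_0$ gives $\mathcal I(H)/(HL)\to1$ in $L^1$. In this range the error function in (i) tends to $1$.

### Equality of limit laws

Consider the bounded and mesoscopic regimes. By (5), $|Y_k|/\Theta\ll_{K,k}1$ for every $\alpha$.

Let $\Xi=1$ in the bounded regime. In the mesoscopic regime let
$$\Xi=\exp\Big(it_0\mathcal N_T+i\sum_jt_j\Gamma_T(x_j)\Big),$$
for any fixed finite choice of real $t_j$ and points $x_j\in[0,1]$.

For fixed $r$, $Y_k^r\,\Xi$ is an $r$-fold integral of weights. By Lemma 3, the expectations of $(Y_k/\Theta)^r\,\Xi$ in the two models differ by $o(1)$. Since $Y_k/\Theta$ is bounded, the same holds for $e^{itY_k/\Theta}\,\Xi$. Proposition 10 then gives, for every real $t$,
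$$\mathbb E_T\big[e^{it\sqrt mI}\,\Xi\big]-\mathbb E\big[e^{it\sqrt mJ}\,\Xi\big]\longrightarrow0 . \tag{8}$$

This holds for every real $f_0\in C^1[0,1]$. For random positive measures on a compact interval, convergence in law of all such integrals implies convergence in law. It remains to find the limits under $\mathbb P$.

### Bounded intervals

Here $M=1$, $\kappa=1/L$ and $m=\log\log X\sim\log\log T$. The measure $\sqrt m\,\rho_m\,dx$ is exactly (1) with $y=X$. So (ii) follows from (8).

### Mesoscopic intervals

Let $z=e^{1/\eta}$, so that $z\to\infty$. Put
$$\Gamma^*(x)=2\operatorname{Re}\sum_{z<p\le X}\mathcal G_p\,p^{-1/2-i\eta x}.$$
By (A), almost surely $\rho_m=(1+o(1))\exp(\Gamma^*-\frac12\mathbb E\Gamma^{*2})$, uniformly on $[0,1]$. By the prime number theorem, uniformly on $[0,1]^2$,
$$\mathbb E\,\Gamma^*(x)\Gamma^*(y)=2\sum_{z<p\le X}\frac{\cos(\eta(x-y)\log p)}p=2\int_1^{e^m}\cos v(x-y)\,\frac{dv}v+o(1).$$

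This covariance equals $2\min(m,\log|x-y|^{-1})+O(1)$, and away from the diagonal it converges uniformly to that of $\Gamma_+$. The covariance of $\Gamma_{+,e^{-m}}$ has the same two properties. By (B), $\sqrt m\,\rho_m\,dx\Rightarrow\mathcal M$.

Under $\mathbb P$, the pair $(\mathcal N_T,\Gamma_T)$ is independent of $\rho_m$. It is a sum over $p\le z$ of independent centred terms that are uniformly $o(1)$. Mertens' estimates give three limits:

- $\operatorname{Var}\mathcal N_T\to1$;
- $\operatorname{Cov}(\mathcal N_T,\Gamma_T(x))\to0$;
- the covariance of $\Gamma_T$ tends to that of $\Gamma_-$.

By Lindeberg's theorem, $(\mathcal N_T,\Gamma_T)$ converges to $(\mathcal N,\Gamma_-)$ in finite-dimensional distributions.

Under $\mathbb P_T$, $\Gamma_T$ is tight in $C[0,1]$. Indeed $\Gamma_T(0)=0$, and Lemma 1(a) gives $\mathbb E_T|\Gamma_T'(x)|^2\ll1$, since the prime powers $p^r$ with $r\ge3$ contribute $O(1)$. With (8), we obtain under $\mathbb P_T$
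$$\big(\mathcal N_T,\ \Gamma_T,\ \sqrt m\,\kappa|M\mathcal L|^2dx\big)\Longrightarrow(\mathcal N,\Gamma_-,\mathcal M),$$
with independent limits.

Finally, $P_H=F_-(0)$ and
$$\frac{|\mathcal L(x)|^2}{\Lambda|P_H|^2}=\frac{e^{\Gamma_T(x)}}{\eta Z_-\,|M(x)F_-(x)|^2}\;\kappa|M(x)\mathcal L(x)|^2 .$$
Mertens' theorem gives $\eta Z_-\to e^\gamma$. Lemma 4 gives $MF_-\to1$ uniformly, in probability. Since $m\sim\log\Lambda$, this proves (iii). ∎
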